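\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\p}{\varphi}
\newcommand{\tf}{\mathring{\nabla}^{2}}
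\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Minkowski type problems in the sphere]{Minkowski type problems in the sphere without barriers or symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide when the classical Minkowski type problems in $\bbS^{n+1}$ can be solved without barriers or symmetry. Let $1\le k<n$. If $n$ is odd, every smooth positive function of the normal is the $k$-th mean curvature of a closed, strictly convex hypersurface. If $n$ is even, this fails for analytic functions arbitrarily close to a constant. For the Christoffel-Minkowski problem we find two strictly convex solutions in every dimension, assuming only the strict form of the convexity condition of Guan and Ma. Together with the theorem of Guang, Li and Wang on the Gauss curvature, this gives a complete answer for all quotients of elementary symmetric polynomials. The proofs use a fixed point index, a min-max argument for a new curvature flow, and a third order obstruction to being variational.
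\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$. The unit normal $\nu$ of a hypersurface in $\bbS^{n+1}\subset\bbR^{n+2}$ is again a point of $\bbS^{n+1}$. Given a positive function $f$ on $\bbS^{n+1}$, we look for a closed, strictly convex hypersurface whose principal curvatures satisfy
\begin{equation}\label{eq:nu}
F(\ka_1,\dots,\ka_n)=f(\nu),
\end{equation}
where $F$ is symmetric and increasing. Passing to the polar hypersurface turns \eqref{eq:nu} into an equation of the form
\begin{equation}\label{eq:x}
F(\ka_1,\dots,\ka_n)=f(x),
\end{equation}
with different $F$ and $f$. Let $H_k$ be the normalized $k$-th elementary symmetric polynomial. The classical cases of \eqref{eq:nu} are the Minkowski problem, the Weingarten problem and the Christoffel-Minkowski problem. They prescribe $H_n(\ka_i)$, $H_k(\ka_i)$ and $H_k(\ka_i^{-1})$ respectively.

In Euclidean space, translation invariance obstructs all three problems. Guan and Ma \cite{GM} solved the Christoffel-Minkowski problem under an integral condition and a convexity condition. Guan and Guan \cite{GG} solved the Weingarten problem for data invariant under a group without fixed points. In the sphere no obstruction is apparent. Nevertheless, the existence theorems for general $F$ need strong additional hypotheses. Gerhardt \cite{Ge} assumed either a symmetry like that in \cite{GG} or a pair of barriers. Bryan, Ivaki and Scheuer \cite{BIS} treated a large class of non-variational equations by curvature flows, again between barriers. Their barrier condition already fails for constant $f$, since geodesic spheres are unstable. Guang, Li and Wang \cite{GLW} removed both hypotheses for the Gauss curvature. Using the variational structure of that equation, they found two solutions for every positive $f$. To our knowledge the corresponding question has remained open for every $k<n$.

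The aim of this paper is to answer it. The answer depends on the parity of the dimension.

\begin{theorem}
Let $1\le k<n$.
\begin{enumerate}[(i)]
\item If $n$ is odd, then $H_k(\ka_i)=f(\nu)$ has a strictly convex solution for every positive $f\in C^\infty(\bbS^{n+1})$.
\item If $n$ is even, there are real analytic functions $f$, arbitrarily $C^\infty$-close to a positive constant, for which $H_k(\ka_i)=f(\nu)$ has no strictly convex solution.
\item For every $n$, the equation $H_k(\ka_i^{-1})=f(\nu)$ has at least two strictly convex solutions, provided $f\in C^\infty(\bbS^{n+1})$ is positive and
\[\bar D^2f^{-1/k}+f^{-1/k}\bar g>0.\]
\end{enumerate}
\end{theorem}

Parts (i) and (ii) hold for general curvature functions; see Section \ref{sec:results}. Let us describe the methods.

For constant $f$ the solutions are the geodesic spheres of one radius, and these form a copy of $\bbS^{n+1}$. We prove curvature estimates that need no information on the position of the hypersurface. Hence the algebraic number of solutions is always $-\chi(\bbS^{n+1})$, which gives (i). For even $n$ this number is zero and a finer analysis is required.

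The equation in (iii) is variational, and we use a min-max argument as in \cite{GLW,Wa}. For $k<n$ two difficulties appear that are absent for the Gauss curvature. The equation itself does not enforce convexity. Moreover, bodies of intermediate energy can degenerate to lunes, that is, to convex sets containing antipodal points. We use a flow that is of expanding type where the curvature is moderate and of contracting type where it is large. An explicit barrier shows that this flow moves away from lunes at a uniform rate.

For (ii) we perturb a constant. Near an umbilic point every curvature equation agrees with a variational one to second order, so a perturbation normally has solutions. There is, however, an obstruction at third order. We choose the radius and the perturbation so that the first two orders of the reduced problem vanish. What remains is a one-form on $\bbS^{n+1}$ that is not closed and whose exact part is at our disposal. On a sphere of odd dimension such a form can be made nowhere zero.

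\section{Definitions and notation}

\begin{defn}\label{conv}
We use the following conventions.
\begin{enumerate}[(i)]
\item The metric and connection of $\bbS^{n+1}$ are $\bar g$ and $\bar D$. On a hypersurface we write $g$, $\nabla$ and $h$ for the metric, connection and second fundamental form. Indices after a semicolon are covariant derivatives, and $x_{;ij}=-h_{ij}\nu-g_{ij}x$.
\item A smooth, closed, connected hypersurface is \emph{strictly convex} if $0<\ka_1\le\dots\le\ka_n$. It is then embedded and bounds a convex body in an open hemisphere, with outer normal $\nu$; see \cite{dCW}. We denote by $\cK$ the space of these bodies with the $C^\infty$-topology.
\item The Gauss map embeds a strictly convex hypersurface as another one, with normal $x$ and principal curvatures $\ka_i^{-1}$; see \cite[Sec.~2]{Ge}. Thus \eqref{eq:nu} for $(F,f)$ is equivalent to \eqref{eq:x} for $(F_*,1/f)$, where
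\[F_*(\ka_i)=1/F(\ka_i^{-1}).\]
We call $F$ \emph{inverse concave} if $F_*$ is concave.
\item For $0\le k\le n$, let $W_k(K)$ be the probability that a uniformly distributed great $k$-sphere meets $K$. Up to a factor this is the $k$-th quermassintegral. Along a variation with normal velocity $V$,
\begin{equation}\label{var}
\frac{d}{dt}W_k(K_t)=\gamma_k\int_{\partial K_t}H_kV,
\end{equation}
with a constant $\gamma_k>0$; see \cite{Re,So}.
\end{enumerate}
\end{defn}

Let $\Gamma_+=\{\ka\in\bbR^n\colon\ka_i>0\}$.

\begin{assum}\label{F}
The function $F\in C^\infty(\Gamma_+)$ is symmetric, positive, strictly monotone, $1$-homogeneous and concave, and $F(1,\dots,1)=1$.
\end{assum}

We write $F^{ij}=\partial F/\partial h_{ij}$ and
\[\cF=F^{ij}g_{ij},\qquad \cA=F^{ij}h_{ik}h^k_j.\]
Concavity and homogeneity give
\begin{equation}\label{conc}
F(\mu)\le\sum_iF^{ii}(\ka)\mu_i\qquad\text{for all }\ka,\mu\in\Gamma_+.
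\end{equation}
In particular $\cF\ge1$. If $F$ is inverse concave, the same bound for $F_*$ reads $\cA\ge F^2$. The function $F$ extends continuously to $\bar\Gamma_+$. Indeed, $\lim_{\e\downarrow0}F(\ka_i+\e)$ is upper semicontinuous as a decreasing limit, and lower semicontinuous by monotonicity and homogeneity.

\begin{defn}
Let $f\in C^\infty(\bbS^{n+1})$ be positive, and put $\p=1/f$. We call $f$ \emph{admissible} for $F$ if either $F_{|\partial\Gamma_+}=0$, or $F$ is inverse concave and
\begin{equation}\label{convex}
\bar D^2\p+\p\bar g>0.
\end{equation}
\end{defn}

For $p\in\bbS^{n+1}$ let $S_p$ be the unit sphere in $p^\perp$, with metric $\hat g$, connection $\hat\nabla$ and Laplacian $\hat\Delta$. We write $\tf$ for the trace-free Hessian on $S_p$, and $\Pi$ for the $L^2$-projection onto the linear functions on $S_p$. If $p$ is an interior point of $K\in\cK$, then
\[\partial K=\{\cos\rho(z)\,p+\sin\rho(z)\,z\colon z\in S_p\}.\]
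We describe $K$ by the function
\[u(z)=\int_0^{\rho(z)}\sin^{n+1}s\,ds.\]
The component of $\int_Kx$ orthogonal to $p$ is $\int_{S_p}uz$. Hence $\Pi u=0$ if and only if $p$ is the \emph{centroid} of $K$, that is, the unit vector in the direction of $\int_Kx$.

The ball $B_r(p)$ corresponds to a constant $u_0$. At $u_0$, the linearizations of the Weingarten operator and of $F$ in the direction $v$ are
\begin{equation}\label{lin}
-nc_r(\hat\nabla^2v+v\hat g)\qquad\text{and}\qquad Lv=-c_r(\hat\Delta+n)v,
\end{equation}
where $c_r=(n\sin^{n+3}r)^{-1}$. The operator $L$ is invertible on $\ker\Pi$, and $\Pi L=0$.

\section{Results}\label{sec:results}

We state the theorems for \eqref{eq:x} and return to \eqref{eq:nu} in Corollary \ref{cor}.

\subsection{General curvature functions}

\begin{thm}\label{thmA}
Let $F$ satisfy Assumption \ref{F} and let $f$ be admissible. If $n$ is odd, then \eqref{eq:x} has a strictly convex solution.

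More generally, let $n$ be arbitrary and let $f$ be invariant under a group $G\subset O(n+2)$ whose space of fixed vectors has odd dimension. Then \eqref{eq:x} has a $G$-invariant, strictly convex solution.
\end{thm}

\begin{rem}~
\begin{enumerate}[(i)]
\item Gerhardt's symmetry assumption in \cite{Ge} is that the space of fixed vectors is a line. By Theorem \ref{thmA}, no symmetry is needed for odd $n$, and a single reflection suffices for even $n$.
\item Inequality \eqref{convex} is the convexity assumption of \cite[Thm.~3.2]{BIS}. That theorem requires two barriers and $F_{*|\partial\Gamma_+}=0$. On the other hand, it allows $f$ to depend on $x$ and $\nu$ simultaneously, which we do not consider.
\item Counting solutions by the Euler characteristic goes back to Schneider \cite{Sc} for curves and to Rosenberg and Smith \cite{RS} for hypersurfaces. The degree in \cite{RS} is defined whenever the solutions form compact sets. This is verified there for the mean, Gauss and special Lagrangian curvatures under pinching conditions. The new ingredient in Theorem \ref{thmA} is compactness for all concave $F$, see Proposition \ref{compact}. We compute the degree directly, which also covers the equivariant case.
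\end{enumerate}
\end{rem}

\subsection{The Christoffel-Minkowski problem}

\begin{thm}\label{thmB}
Let $1\le k\le n$ and let $f\in C^\infty(\bbS^{n+1})$ be a positive function satisfying \eqref{convex}. Then at least two strictly convex hypersurfaces satisfy
\[H_k^{1/k}(\ka)=f(x).\]
\end{thm}

\begin{rem}
By duality this is part (iii) of the theorem in the introduction. It is the spherical counterpart of the theorem of Guan and Ma \cite{GM}. Their integral condition disappears, but we need the strict inequality in \eqref{convex}. The case $k=1$ gives two convex hypersurfaces of prescribed mean curvature. For $k=n$, condition \eqref{convex} is unnecessary by \cite{GLW}. A Minkowski problem in $\bbS^3$ for a different Gauss map, the left-invariant one, was recently solved in \cite{GLZ}.
\end{rem}

\subsection{An obstruction for even \texorpdfstring{$n$}{n}}

Put $H=H_1$ and $q_j=\sum_i(\ka_i-H)^j$. By symmetry and homogeneity there are constants $a_2,a_3$ such that, near a positive umbilic point,
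\begin{equation}\label{jet}
F=H-\frac{a_2}{2n(n-1)}\frac{q_2}{H}+\frac{a_3}{3n(n-1)(n-2)}\frac{q_3}{H^2}+O(q_2^2).
\end{equation}
If $n=2$, then $q_3=0$. In that case we omit all terms containing $q_3$ and set $a_3=0$. Define
\[\omega(F)=a_3-a_2(a_2-1).\]
The polynomials $H_j$ have the expansion
\begin{equation}\label{Hj}
H_j=H^j-\frac{j(j-1)}{2n(n-1)}H^{j-2}q_2+\frac{j(j-1)(j-2)}{3n(n-1)(n-2)}H^{j-3}q_3+O(q_2^2).
\end{equation}
So for $F=(H_l/H_m)^{1/(l-m)}$ with $0\le m<l\le n$ we find $a_2=l+m-1$ and $a_3=l^2+lm+m^2-3(l+m)+2$. Therefore
\begin{equation}\label{omega}
\omega(F)=-lm.
\end{equation}
This vanishes exactly for $F=H_l^{1/l}$, in which case \eqref{eq:x} is variational by \eqref{var}.

\begin{thm}\label{thmC}
Let $n$ be even and let $F$ satisfy Assumption \ref{F}. Suppose that $F$ is inverse concave or vanishes on $\partial\Gamma_+$, and that $\omega(F)\ne0$. Then there are real analytic, admissible functions $f_\e$, converging smoothly to $(n+3)^{-1/2}$ as $\e\to0$, such that $F=f_\e(x)$ has no strictly convex solution for small $\e>0$.
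\end{thm}

\begin{cor}\label{cor}
Let $0\le m<l\le n$ and $F=(H_l/H_m)^{1/(l-m)}$. Consider all positive $f\in C^\infty(\bbS^{n+1})$ if $m=0$, and those with $\bar D^2f+f\bar g>0$ if $m>0$. The equation $F=f(\nu)$ has a strictly convex solution for every such $f$ if and only if $n$ is odd or $l=n$. If $l=n$, it has at least two.
\end{cor}

\begin{proof}
The function $F_*=(H_{n-m}/H_{n-l})^{1/(l-m)}$ is concave and inverse concave, see \cite{An}. It vanishes on $\partial\Gamma_+$ if $m=0$. Hence $1/f$ is admissible for $F_*$, and Theorem \ref{thmA} covers odd $n$. For $l=n$, use Theorem \ref{thmB} if $m>0$ and the theorem of \cite{GLW} if $m=0$. For $l<n$ we have $\omega(F_*)\ne0$ by \eqref{omega}, so Theorem \ref{thmC} applies when $n$ is even.
\end{proof}

The case $m=0$ of this argument gives parts (i) and (ii) of the theorem in the introduction.

\section{Evolution equations}

Let $\Phi\in C^\infty(0,\infty)$ satisfy $\Phi'>0$ and $\Phi(y)=-1/y$ for $y\le\max f$. We consider strictly convex solutions of
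\begin{equation}\label{flow}
\dot x=V\nu,\qquad V=\Phi(f)-\Phi(F)=-\p-\Phi(F).
\end{equation}
The stationary ones are the solutions of \eqref{eq:x}. We evaluate $\Phi$ and its derivatives at $F$, and put $\p_\nu=d\p(\nu)$ and
\[\cL=\partial_t-\Phi'F^{ij}\nabla_i\nabla_j.\]

\begin{lemma}
In an orthonormal frame, and for any fixed $e\in\bbR^{n+2}$,
\begin{align}
\cL V&=\big(\Phi'(\cA+\cF)-\p_\nu\big)V,\label{evV}\\
\cL h^j_i&=\big(\Phi'(\cA-\cF)-\p_\nu\big)h_{ij}-(\Phi'F+V)h_{im}h_{mj}+(\Phi+\Phi'F)\de_{ij}\notag\\
&\quad+\Phi'F^{kl,rs}h_{kl;i}h_{rs;j}+\Phi''F_{;i}F_{;j}+(\bar D^2\p+\p\bar g)(x_{;i},x_{;j}),\label{evh}\\
\cL\ip{x}{e}&=\Phi'\cF\ip xe+(\Phi'F+V)\ip\nu e,\label{evx}\\
\cL\ip{\nu}{e}&=\Phi'\cA\ip\nu e+(\Phi'F-V)\ip xe+\ip{\nabla\p}{e}.\label{evnu}
\end{align}
Moreover, every strictly convex hypersurface satisfies
\begin{equation}\label{simons}
F^{kl}h_{ij;kl}=F_{;ij}-F^{kl,rs}h_{kl;i}h_{rs;j}+F(h_{im}h_{mj}-\de_{ij})+(\cF-\cA)h_{ij}.
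\end{equation}
\end{lemma}

\begin{proof}
Equations \eqref{evV}, \eqref{evh} and \eqref{simons} are derived in \cite[Sec.~4]{BIS}; take $\sigma=K_N=1$ and $\phi=-\p$ there. The other two follow from $\dot\nu=-\nabla V-Vx$, the Gauss formula, and
\[\nu_{;ij}=h_{ij;k}x_{;k}-h_{im}h_{mj}\nu-h_{ij}x.\qedhere\]
\end{proof}

The next inequality is taken from \cite[Sec.~5.1]{BIS}, where $\Phi(y)=-1/y$.

\begin{lemma}\label{lemB}
Let $F$ be inverse concave and let $y\mapsto y\Phi(y)$ be non-decreasing and convex. Suppose $\bar D^2\p+\p\bar g\ge n\de_0\bar g$ with $\de_0>0$. Then $B=\sum_i\ka_i^{-1}$ satisfies
\[\cL B\le-\de_0B^2+(\Phi'\cF+\p_\nu)B+n(\Phi'F+V).\]
\end{lemma}

\begin{proof}
In a frame that diagonalizes $h$,
\[\cL B=-\sum_i\ka_i^{-2}\Big(\cL h^i_i+2\Phi'\sum_{k,l}F^{kk}\ka_l^{-1}h_{kl;i}^2\Big).\]
Inverse concavity implies, cf.\ \cite{Ur},
\[F^{kl,rs}h_{kl;i}h_{rs;i}+2\sum_{k,l}F^{kk}\ka_l^{-1}h_{kl;i}^2\ge\frac2FF_{;i}^2.\]
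So, by \eqref{evh}, the gradient terms in the bracket are at least $(\Phi''+2\Phi'/F)F_{;i}^2\ge0$. Now use $\Phi+\Phi'F\ge0$, $\cA\ge0$ and $n\sum_i\ka_i^{-2}\ge B^2$.
\end{proof}

\section{Proofs of Theorems}

\subsection{Curvature estimates}

\begin{prop}\label{compact}
Let $F$ satisfy Assumption \ref{F}. Let $f_j$ and $f$ be admissible, with $f_j\to f$ smoothly. If $\partial K_j$ is a strictly convex solution of $F=f_j(x)$, then a subsequence of $K_j$ converges in $\cK$. If $f$ is constant, then all strictly convex solutions of $F=f$ are geodesic spheres.
\end{prop}

\begin{proof}
We drop the index $j$. At a maximum point of $\ka_n$, identity \eqref{simons} and the concavity of $F$ give
\begin{equation}\label{upper}
\sum_iF^{ii}(\ka_n-\ka_i)(\ka_n\ka_i+1)\le-f_{;nn}\le C(1+\ka_n).
\end{equation}
If $f$ is constant, this point is umbilic. Then $\ka_n\le f=F$ everywhere, so all points are umbilic.

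Suppose that $\max\ka_n\to\infty$ along a subsequence, and evaluate at the maximum points. If $\ka_i\le\ka_n/2$, then \eqref{upper} gives $F^{ii}(\ka_n\ka_i+1)\le C$. If $\ka_i>\ka_n/2$, then $F^{ii}\le F/\ka_i\le C/\ka_n$. We may assume that $\ka_i\to0$ for $i$ in some index set $I$, and that the other $\ka_i$ are bounded away from zero. Then all $F^{ii}$ are bounded, and $F^{ii}\to0$ for $i\notin I$.

For $t>0$ let $\mu^t_i=1$ if $i\in I$ and $\mu^t_i=t$ otherwise. Passing to the limit in \eqref{conc}, we obtain $F(\mu^t)\le C$ with $C$ independent of $t$. If $I$ is empty, this is absurd. Otherwise put $\e=\max_{i\in I}\ka_i$. Then $\ka\le\e\mu^t$ for $t=\ka_n/\e$, and so $f=F(\ka)\le C\e\to0$. This contradiction proves $\ka_n\le C$.

If $F$ vanishes on $\partial\Gamma_+$, the bound $\ka_1\ge c$ follows from the continuity of $F$ on $\bar\Gamma_+$. Otherwise we apply Lemma \ref{lemB} with $\Phi(y)=-1/y$ and $V=0$. At a maximum point of $B$ it gives $B\le C\cF$. By concavity,
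\[1\le\ka_1B\le C\ka_1\cF\le2C\big(F(\ka_i)-F(\ka_i-\ka_1/2)\big).\]
Since $\ka$ is bounded and $F$ is uniformly continuous on bounded sets, the right-hand side tends to zero with $\ka_1$. Hence $B\le C$.

The inner parallel hypersurfaces are strictly convex up to a distance that depends only on the bound for $\ka_n$. By \cite{dCW} they bound nested convex bodies, so $K$ contains a ball of uniform radius. The radial function about its center is uniformly bounded in $C^2$ and stays away from $0$ and $\pi$. It solves a uniformly elliptic, concave equation. The Evans-Krylov and Schauder estimates complete the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

The first statement is the case of the trivial group. Let $Z$ be the set of fixed points of $G$ in $\bbS^{n+1}$. It is a great sphere of even dimension, so $\chi(Z)=2$. Define
\[X=\{(p,u)\colon p\in Z,\ u\in C^1(S_p)\text{ is $G$-invariant},\ \Pi u=0\}.\]
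Rotations of the span of $Z$ commute with $G$ and trivialize $X\to Z$ locally. Thus $X$ is a metrizable topological Banach manifold, and hence an absolute neighborhood retract. We use the fixed point index for locally compact maps of such spaces with compact fixed point sets, see \cite{GD}.

The functions $f_t=(1-t+t\p)^{-1}$, $0\le t\le1$, are admissible. Write the equation $F-f_t(x)=0$ as $\cN_t(p,u)=0$. Let $\cS\subset[0,1]\times X$ be the set of $G$-invariant, strictly convex solutions, each described about its centroid. By Proposition \ref{compact}, $\cS$ is compact in the $C^\infty$-topology.

Choose $\Lambda$ so large that along $\cS$ the elliptic operators $D_u\cN_t+\Lambda$ have positive coefficients of order zero. They are then invertible. By the implicit function theorem and the compactness of $\cS$, for $(t,p,u)$ near $\cS$ in $[0,1]\times X$ the equation
\[\cN_t(p,w)+\Lambda(w-u)=0\]
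has a unique solution $w$ that is $C^{2,1/2}$-close to the nearby elements of $\cS$. It depends continuously on $(t,p,u)$, and it is $G$-invariant by uniqueness. Write $\Pi w=\ip{\xi}{\cdot}$, so that $\xi\in T_pZ$ is small. Let $R$ be the rotation in the plane of $p$ and $\xi$ with $Rp=\exp_p\xi$, and put
\[T_t(p,u)=\big(Rp,\,(w-\Pi w)\circ R^{-1}\big)\in X.\]
This map is compact on a neighborhood of $\cS$. At a fixed point we have $\xi=0$ and $w=u$. So the fixed point set is $\cS$, and the index of $T_t$ does not depend on $t$.

For $t=0$ the fixed points are the balls $(p,u_0)$, $p\in Z$, of radius $\pi/4$. By \eqref{lin},
\[w=u_0+A(u-u_0)+o(\|u-u_0\|_{C^1}),\qquad A=\Lambda(L+\Lambda)^{-1}.\]
The compact operator $A$ commutes with $\Pi$. Its eigenvalue on the constants is larger than $1$, and its other eigenvalues on $\ker\Pi$ lie in $(0,1)$. We first deform the error term linearly to zero. Then we deform $A$ linearly to $v\mapsto2\bar v$, where $\bar v$ is the mean value of $v$. Throughout, the linear part does not have the eigenvalue $1$ on $\ker\Pi$. So no new fixed points appear in a small neighborhood of $\{u=u_0\}$. The final map is
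\[(p,u)\mapsto(p,\,u_0+2(\bar u-u_0)).\]
It takes values in $Z\times\bbR$, and there it is the product of the identity of $Z$ with an expansion of the line. Its index is $-\chi(Z)\ne0$. Hence $T_1$ has a fixed point.\qed

\subsection{Proof of Theorem \ref{thmB}}

In this subsection $F=H_k^{1/k}$, which is concave and inverse concave. We put $W=W_k$ and
\[J(K)=W(K)-\gamma_k\int_Kf^k.\]
Let $\eta$ be a smooth convex function with $\eta=0$ on $[0,\max f]$ and $\eta''(y)=2$ for large $y$. Define
\[\Phi(y)=\frac{\e\eta(y)-1}{y}.\]
Since $(\eta/y)''=O(y^{-3})$, we can fix $\e>0$ so small that $\Phi$ is concave. The function $y\Phi$ is non-decreasing and convex, $\Phi(y)/y\to\e$ as $y\to\infty$, and
\begin{equation}\label{Phi}
\Phi\ge-\frac1y,\qquad\max(c,y^{-2})\le\Phi'\le C(1+y^{-2}),\qquad|y\Phi'-\Phi|\le C(1+y^{-1}).
\end{equation}
The flow \eqref{flow} exists for a short time from any body in $\cK$ and depends continuously on it. By \eqref{var},
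\[\frac d{dt}J=-\gamma_k\int_{\partial K_t}(F^k-f^k)(\Phi(F)-\Phi(f))\le0,\]
with equality only at solutions of \eqref{eq:x}.

The point of the next lemma is that its estimates involve the initial body only through $W(K_0)$.

\begin{lemma}\label{smooth}
For all $\de,m_0>0$ there is $\tau>0$ with the following property. Let $K_t\in\cK$, $0\le t<T\le\tau$, solve \eqref{flow}, and suppose
\[W(K_0)\le1-\de,\qquad W(K_t)\ge m_0\quad\text{for all }t.\]
Then for every $t_0>0$ the bodies $K_t$ with $t\ge t_0$ lie in a compact subset of $\cK$ that depends only on $t_0,\de,m_0$ and $f$. In particular, the solution extends beyond $T$.
\end{lemma}

\begin{proof}
\emph{Step 1. The bodies move into the interior of a hemisphere.} Let
\[K_0^+=\{v\in\bbS^{n+1}\colon\ip vx\ge0\text{ for all }x\in K_0\}.\]
If a great $k$-sphere misses $K_0$, then by separation the orthogonal great $(n-k)$-sphere meets $K_0^+$. So a random great $(n-k)$-sphere meets $K_0^+$ with probability at least $\de$. It meets a fixed great $k$-sphere with probability zero. Hence there is $\e_1=\e_1(\de)>0$ such that $K_0^+$ is not contained in the $\e_1$-neighborhood of any great $k$-sphere.

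We can therefore choose $k+2$ interior points of $K_0^+$, each at distance at least $\e_1/2$ from the great sphere spanned by the previous ones. Their convex hull contains a $(k+1)$-dimensional geodesic disk whose radius is bounded below in terms of $\de$. This means that in suitable orthonormal coordinates $x=(x_0,y,y')\in\bbR\times\bbR^{k+1}\times\bbR^{n-k}$,
\[x_0>\alpha_0|y|\quad\text{on }K_0,\qquad\alpha_0=\alpha_0(\de)\in(0,1].\]
With a constant $C_1$ to be chosen, let
\[\psi=\alpha(t)|y|+\beta t-x_0,\qquad\alpha^2=\alpha_0^2-2C_1t,\qquad\beta=\tfrac14\min\p.\]
Fix $\tau$ such that $\alpha\ge\alpha_0/2$ and $\beta t\le1/2$ for $t\le\tau$. We claim that $\psi<0$ on $\partial K_t$.

Suppose not, and consider a zero of $\psi$ at the first time at which one occurs. There $y\ne0$. Otherwise $\psi$ would have a convex corner in some direction tangent to $\partial K_t$, and could not be maximal. The set $\{\psi\le0\}$ is convex and contains $K_t$, so $\nu=\bar D\psi/|\bar D\psi|$. At this point
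\[|\bar D\psi|^2=1+\alpha^2-\beta^2t^2\in[\tfrac14,4],\qquad\bar D^2\psi=\alpha D^2|y|+\beta t\,\bar g,\]
where $D^2$ is the Euclidean Hessian. Moreover $|\bar D\psi|\,h\ge\bar D^2\psi$ on the tangent space of $\partial K_t$. This space contains the $k$-dimensional space of vectors in $\bbR^{k+1}$ orthogonal to $y$, on which $D^2|y|=\bar g/|y|$. Hence at least $k$ principal curvatures are at least $\alpha/(2|y|)$. So $2/F\le C_1|y|/\alpha$ with $C_1=C_1(n,k)$, which fixes $C_1$. Since $V\le-\p+1/F$,
\[0\le\frac{d}{dt}\psi=\dot\alpha|y|+\beta+|\bar D\psi|V\le-\frac{C_1|y|}{\alpha}+\beta-2\beta+\frac{C_1|y|}{\alpha}<0.\]
This proves the claim. In particular $x_0\ge\beta t$ on $K_t$.

\emph{Step 2. Lower curvature bound.} Let $t_1=t_0/4$ and $\sigma=\beta t_1/2$. From now on constants may depend on $t_0$. For $t\ge t_1$ we have $x_0\ge2\sigma$. As in \cite[Sec.~5.1]{BIS}, consider
\[w=\log B-\log(x_0-\sigma).\]
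By \eqref{Phi}, $|\Phi'F+V|\le C(1+1/F)$ and $\Phi'\cF\ge F^{-2}$. At a spatial maximum of $w$ with $B\ge1$ the gradient terms cancel. Lemma \ref{lemB} and \eqref{evx} give
\[\partial_tw\le-\de_0B-\frac{\sigma}{x_0-\sigma}\Phi'\cF+C\Big(1+\frac1F\Big)\le-\de_0B+C.\]
Since $B$ is comparable to $e^w$, we get $B\le C(1+(t-t_1)^{-1})$. Thus $\ka_1\ge c$ for $t\ge2t_1$.

\emph{Step 3. Upper curvature bound.} Because $W(K_t)\ge m_0$, the diameter of $K_t$ is bounded below. For $t\ge2t_1$, central projection to the plane $x_0=1$ maps $K_t$ to a bounded Euclidean convex body whose curvatures and diameter are bounded below. By Blaschke's rolling theorem its width in every direction is bounded below, and hence so is its inradius. So for each $t_2\ge2t_1$, the body $K_{t_2}$ contains a ball $B_{2\rho}(q)$ with uniform $\rho$. By comparison with shrinking balls, $B_\rho(q)\subset K_t$ for $t_2\le t\le t_2+\tau_1$, where $\tau_1>0$ is uniform.

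On this interval $s=-\ip\nu q$ satisfies $s\ge\sin\rho=:2s_0$. Following Tso \cite{Ts}, let $Q=-V/(s-s_0)$. When $F$ is large, $Q$ is comparable to $F$. At a large spatial maximum of $Q$, equations \eqref{evV} and \eqref{evnu} yield
\[\partial_t\log Q\le\Phi'\cF-s_0\Phi'\cA+CF\le-cF^2+CF.\]
Here we used \eqref{Phi}, $\cF\le F/\ka_1\le CF$ and $\cA\ge F^2$. Hence $F\le C(1+(t-t_2)^{-1/2})$, and therefore $F\le C$ for $t\ge3t_1$. Since $F^k\ge c\,\ka_n\ka_1^{k-1}$, also $\ka_n\le C$.

On each of the time intervals above, the radial function about $q$ now solves a uniformly parabolic equation with uniform $C^2$-bounds. As $\Phi(F)$ is concave in $h$, the estimates of Krylov \cite{Kr} and Schauder theory bound all derivatives for $t\ge t_0$.
\end{proof}

Next we set up the min-max scheme. Let $r(K)$ be the inradius of $K$. By Crofton's formula $|\partial K|$ is a multiple of $W_1(K)$, and $W_1\le W_k$. Integrating the areas of the inner parallel sets gives
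\begin{equation}\label{vol}
|K|\le r(K)|\partial K|\le Cr(K)W(K).
\end{equation}
If $W(K)$ is small, then so is $r(K)$. Hence there is $m_*\in(0,1/4)$ such that
\begin{equation}\label{pass}
W(K)=2m_*\quad\Longrightarrow\quad J(K)\ge m_*.
\end{equation}
The supremum of $J$ over all balls is smaller than $1$. Fix $m^*<1$ larger than this supremum.

The bodies with $W$ close to $1$ are not covered by Lemma \ref{smooth}. We deform them by dilations instead. Let $p$ be the center of the largest ball in $K$. It is the circumcenter of $K^+$, so it is unique and continuous in $K$, and it is an interior point of the strictly convex body $K^+$. Thus $K$ lies in the open hemisphere about $p$. For $s\ge0$ let $K^s\supset K$ be the body whose radial function about $p$ is given by $\tan\rho_s=e^s\tan\rho$. It is the image of $K$ under a projective map, so $K^s\in\cK$.

\begin{lemma}\label{dilate}
There are $c,C>0$ such that the following holds for all small $\de$. If $1-4\de\le W(K)\le1-\de$ and $J(K)\le m^*$, then for $0\le s\le1$,
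\[\frac d{ds}W(K^s)\le C\de,\qquad\frac d{ds}J(K^s)\le-c\sqrt\de.\]
\end{lemma}

\begin{proof}
The projective maps form a smooth flow on the Grassmannian of great $k$-spheres, whose generator has uniformly bounded divergence. They carry the spheres missing $K$ to the spheres missing $K^s$. So $\frac d{ds}W(K^s)\le C(1-W(K^s))\le4C\de$.

For small $\de$ we have $\gamma_k\int_Kf^k=W-J\ge(1-m^*)/2$. By \eqref{vol}, $r=r(K)$ is bounded below independently of $\de$. Also, a direct computation for balls gives
\[\de\le1-W(B_r)\le C\cos^{k+1}r\le C\cos^2r.\]
Let the largest ball touch $\partial K$ in the direction $z_0\in S_p$. The supporting great sphere at that point shows that $\tan\rho(z)\le2\tan r$ whenever $\ip z{z_0}\ge1/2$. For these $z$ we get $\cos\rho_s\ge c\cos r\ge c\sqrt\de$. Therefore
\[\frac d{ds}\int_{K^s}f^k=\int_{S_p}f^k\sin^{n+1}\rho_s\cos\rho_s\,dz\ge c\sqrt\de.\]
For small $\de$ this dominates the derivative of $W$.
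\end{proof}

Fix such a $\de<1/8$. Choose radii $r_0<r_1<\pi/2$ with $W(B_{r_0})<m_*/2$ and $W(B_{r_1})>1-\de/2$. Define
\[\hat J(K)=\begin{cases}J(K)&\text{if }W(K)\le1-\de,\\0&\text{otherwise}.\end{cases}\]
Let $\cS_m\subset\cK$ be the set of solutions of \eqref{eq:x} with $J=m$.

\begin{lemma}\label{deform}
There is a continuous map $\Psi\colon\cK\to\cK$, fixing all balls of radius $r_0$ and $r_1$, with the following property. Let $m\in[m_*,m^*)$ and let $U\subset\cK$ be an open set containing $\cS_m$, where $U=\emptyset$ is allowed if $\cS_m=\emptyset$. Then for all small $\theta>0$,
\[\hat J(K)\le m+\theta\quad\Longrightarrow\quad\hat J(\Psi K)\le m-\theta\ \text{ or }\ \Psi K\in U.\]
\end{lemma}

\begin{proof}
Choose smooth functions $\chi_1,\chi_2,\zeta$ with values in $[0,1]$ as follows:
\begin{itemize}
\item $\chi_1=1$ on $[1-3\de,1-\de]$, and $\chi_1=0$ outside $(1-4\de,1-\de/2)$;
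\item $\chi_2=1$ on $(-\infty,1-2\de]$, and $\chi_2=0$ on $[1-\de,\infty)$;
\item $\zeta=0$ on $(-\infty,m_*/2]$, and $\zeta=1$ on $[3m_*/4,\infty)$.
\end{itemize}
Let $\Psi_1K=K^s$ with $s=\chi_1(W(K))$. Let $\tau$ be given by Lemma \ref{smooth} for $m_0=m_*/2$. For the flow $K_t$ starting at $K$, let $t(\sigma)$ solve $t'=\zeta(J(K_t))$ with $t(0)=0$. Put
\[\Psi_2K=K_{t(\sigma)},\qquad\sigma=\tau\chi_2(W(K)).\]
A body is moved by $\Psi_2$ only if $W(K)<1-\de$, and only as long as $W\ge J\ge m_*/2$. So by Lemma \ref{smooth}, $\Psi_2$ is well defined and continuous. It does not increase $J$. The map $\Psi=\Psi_2\Psi_1$ fixes the balls of radius $r_0$ and $r_1$.

Let $\hat J(K)\le m+\theta\le m^*$ and $K'=\Psi_1K$. If $W(K')>1-\de$, then $\Psi K=K'$ and $\hat J(\Psi K)=0$. Otherwise $W(K)\le1-\de$, and $J(K')\le J(K)\le m+\theta$ by Lemma \ref{dilate}.

Suppose $1-2\de<W(K')\le1-\de$. Then either $s=1$, or the dilation has increased $W$ by at least $\de$. In both cases Lemma \ref{dilate} shows that $s$ is bounded below. Hence $J(K')\le m+\theta-c\sqrt\de\le m-\theta$ for small $\theta$.

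It remains to treat the case $W(K')\le1-2\de$. If the conclusion failed for a sequence $\theta\to0$, there would be bodies $K_j'$ with
\[W(K_j')\le1-2\de,\qquad J(K_j')\to m,\qquad J(\Psi_2K_j')\to m,\qquad\Psi_2K_j'\notin U.\]
For large $j$ we have $\zeta=1$ along their flows, so $\Psi_2K_j'$ is the flow at time $\tau$. By Lemma \ref{smooth}, a subsequence of these flows converges smoothly on $[\tau/2,\tau]$. The limit has $J\equiv m$ and is therefore stationary. So $\Psi_2K'_j$ subconverges to an element of $\cS_m\subset U$, a contradiction.
\end{proof}

We now finish the proof of Theorem \ref{thmB}. Let $m_1$ be the infimum of $\sup\hat J$ over all continuous paths in $\cK$ from a ball of radius $r_0$ to a ball of radius $r_1$. Let $Y=\bbS^{n+1}\times[r_0,r_1]$. Let $m_2$ be the infimum of $\sup\hat J\circ\iota$ over all continuous maps $\iota\colon Y\to\cK$ with $\iota(p,r)=B_r(p)$ on $\partial Y$. By \eqref{pass},
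\[m_*\le m_1\le m_2<m^*.\]
Both classes are preserved by $\Psi$. Lemma \ref{deform} with $U=\emptyset$ shows that $\cS_{m_1}$ and $\cS_{m_2}$ are not empty. If $m_1<m_2$, we are done.

Suppose $m_1=m_2=m$ and that $\cS_m$ consists of a single body. Let $U$ be the set of bodies whose centroid lies in the open hemisphere about the centroid of this body. By Lemma \ref{deform} there is a map $\iota$ as above with $\hat J\circ\iota\le m-\theta$ outside $\iota^{-1}(U)$. The set
\[E=\{\hat J\circ\iota\ge m-\theta/2\}\subset\iota^{-1}(U)\]
is compact and disjoint from $\partial Y$. By the definition of $m_1$, it separates the two components of $\partial Y$.

Mollify the characteristic function of the component of $Y\setminus E$ that contains $\{r=r_1\}$, and take a regular level set. This gives a closed hypersurface of $Y$ which lies in $\iota^{-1}(U)$ and is homologous to $\{r=r_0\}$. On $\{r=r_0\}$ the centroid of $\iota(p,r)$ is $p$. So on this hypersurface the centroid map has degree one, although it takes values in a hemisphere. This contradiction shows that there are at least two solutions.\qed

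\subsection{Proof of Theorem \ref{thmC}}

We use a Lyapunov-Schmidt reduction to the space of centers, in the spirit of \cite{Ye}. Throughout, $n$ is even and
\[\cos r=(n+4)^{-1/2},\qquad\bar\ka=\cot r=(n+3)^{-1/2}.\]
Let $\cH_j$ be the space of spherical harmonics of degree $j$ on $\bbS^{n+1}$. The operator
\[M\psi(p)=\int_{B_r(p)}\psi\]
acts on $\cH_j$ as multiplication by a number $\mu_j$. Our choice of $r$ is explained by the next lemma.

\begin{lemma}\label{mult}
We have $\mu_3=0$, while $\mu_0,\mu_2,\mu_4,\mu_6\ne0$. Only finitely many $\mu_j$ vanish.
\end{lemma}

\begin{proof}
Clearly $\mu_0>0$. Let $\lambda=n/2+1$ and $t=\cos r$, so that $2(\lambda+1)t^2=1$. For $j\ge1$, the Funk-Hecke formula shows that $\mu_j$ is a non-zero multiple of $C^\lambda_{j-1}(t)$, where $C^\lambda_j$ are the Gegenbauer polynomials. Up to non-zero factors, $C_1^\lambda$, $C_2^\lambda$, $C_3^\lambda$ and $C_5^\lambda$ are
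\begin{gather*}
t,\qquad2(\lambda+1)t^2-1,\qquad t\big(2(\lambda+2)t^2-3\big),\\
t\big(4(\lambda+3)(\lambda+4)t^4-20(\lambda+3)t^2+15\big).
\end{gather*}
Only the second vanishes at our $t$; the last equals $3t(2\lambda+1)(\lambda-1)/(\lambda+1)^2$.

Since $\lambda$ is an integer, the generating function $\sum_jC_j^\lambda(t)z^j=(1-2tz+z^2)^{-\lambda}$ is rational. So $C_j^\lambda(t)$ is a non-zero linear recurrence sequence with characteristic roots $e^{\pm ir}$. Their ratio is not a root of unity, because $2\cos2r=4/(n+4)-2$ is rational but not an integer. By the Skolem-Mahler-Lech theorem \cite{Le}, such a sequence has finitely many zeros.
\end{proof}

For $\psi_1\in\cH_3$ and $p\in\bbS^{n+1}$ put
\[y_p(z)=\psi_1(\cos r\,p+\sin r\,z),\qquad z\in S_p.\]
Differentiating $M\psi_1=0$ gives $\Pi y_p=0$. So there is a unique $w_p\in\ker\Pi$ with $(\hat\Delta+n)w_p=y_p$. Define a one-form $\beta$ on $\bbS^{n+1}$ by
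\[\beta_p(v)=\int_{S_p}\ip vz\,y_p\,|\tf w_p|^2\,dz.\]
It is real analytic, since at $p=Oe_0$, $O\in O(n+2)$, it is given by a cubic polynomial in $\psi_1\circ O$.

\begin{lemma}\label{notclosed}
There is $\psi_1\in\cH_3$ for which $d\beta\not\equiv0$.
\end{lemma}

\begin{proof}
In coordinates $x_0,\dots,x_{n+1}$ consider the harmonic cubics
\[\psi_1=x_0\re(x_1+ix_2)^2+\re(x_1+ix_2)^3+\vartheta\,x_3\big((n+4)x_0^2-|x|^2\big),\qquad\vartheta\in\bbR.\]
We work at $p=e_0$ and drop the subscript $p$. The last term vanishes on $\partial B_r(e_0)$. So, independently of $\vartheta$,
\[y=y_2+y_3,\qquad w=-\frac{y_2}{n+2}-\frac{y_3}{2(n+3)},\]
where $y_j$ is a positive multiple of $\re(z_1+iz_2)^j$.

To differentiate $\beta$ in a direction $e\perp e_0$, we rotate in the plane of $e_0$ and $e$; this realizes parallel transport. The derivatives of $y$ and $w$ are affine in $\vartheta$. The coefficients of $\vartheta$ are
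\[-cz_3\ip ez\qquad\text{and}\qquad\frac{c}{n+2}z_3\ip ez+\text{const},\]
where $c=2(n+4)\cos r\sin^2r$. Let $e^\top$ be the component of $e$ tangent to $S_p$. The trace-free Hessian of $z_3\ip ez$ is the trace-free part of $e_3^\top\otimes e^\top+e^\top\otimes e_3^\top$. Hence $(\bar D_e\beta)(v)$ is affine in $\vartheta$, and the coefficient of $\vartheta$ is
\[-c\int\ip vz\ip ez\,z_3|\tf w|^2+\frac{4c}{n+2}\int\ip vz\,y\,\tf w(e_3^\top,e^\top).\]
The first integral is symmetric in $e$ and $v$. So the coefficient of $\vartheta$ in $d\beta(e_3,e_1)$ is a positive multiple of
\[I=\int y\,\tf w(e_3^\top,X),\qquad X=z_1e_3-z_3e_1.\]

Regard $y_j$ as a harmonic polynomial on $\bbR^{n+1}$. Then $\tf y_j=D^2y_j+\frac{j(j-1)}ny_j\hat g$ on tangent vectors. Since $y_j$ does not depend on $z_3$,
\[\tf y_j(e_3^\top,X)=(j-1)\Big(z_3^2\,\partial_1y_j+\frac jnz_1y_j\Big).\]
The terms of $I$ that are quadratic in $y_2$ or in $y_3$ are odd and integrate to zero. Thus
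\[-I=\frac1{n+3}\int y_2\Big(z_3^2\partial_1y_3+\frac3nz_1y_3\Big)+\frac1{n+2}\int y_3\Big(z_3^2\partial_1y_2+\frac2nz_1y_2\Big).\]
The function $\partial_1y_3$ is a positive multiple of $y_2$. Integrating first over the angle in the $(z_1,z_2)$-plane, we find $\int z_3^2y_3\partial_1y_2=0$ and $\int z_1y_2y_3>0$. So $I<0$, and $d\beta\ne0$ at $e_0$ for all but one value of $\vartheta$.
\end{proof}

The next lemma is where the parity of $n$ is essential.

\begin{lemma}\label{nozero}
Let $\alpha$ be a smooth one-form on $\bbS^{n+1}$ with $d\alpha\ne0$ on a dense set. Then there is a polynomial $\psi_3$ such that $\alpha-d(M\psi_3)$ has no zeros.
\end{lemma}

\begin{proof}
Let $\cY=\bigoplus_{\mu_j=0}\cH_j$, which has finite dimension by Lemma \ref{mult}. It suffices to find a smooth $\chi\perp\cY$ such that $\alpha+d\chi$ has no zeros. Indeed, $\chi$ is then a $C^1$-limit of polynomials orthogonal to $\cY$, and these are images of polynomials under $M$.

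Identify $\bbR^{n+2}$ with $\mathbb C^{n/2+1}$ and let $b_0=\sum_jj|z_j|^2$. The critical set of $b_0$ on the sphere consists of the coordinate circles $C_j$. The Hopf field $\xi_0(x)=ix$ is tangent to these circles, and $db_0(\xi_0)=0$ everywhere. Also $b_0\in\cH_0\oplus\cH_2$, so $b_0\perp\cY$. Fix a non-empty open set $\Omega$ whose closure avoids the circles. The elements of $\cY$ are analytic, so the projection $C_c^\infty(\Omega)\to\cY$ is onto. We fix a linear right inverse of it.

There are diffeomorphisms $\phi$, arbitrarily $C^1$-close to the identity, with
\[\oint_{\phi(C_j)}\alpha\ne0\qquad\text{for all }j.\]
To see this, note that the unit vectors $T$ with $d\alpha(\cdot,T)\ne0$ form an open dense set. After a small rotation, each circle has such a tangent vector. The variation $\oint d\alpha(X,T)$ of its period is then non-zero for some vector field $X$ supported near that circle. Flowing along these fields for a short time gives $\phi$.

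The component of $b_0\circ\phi^{-1}$ in $\cY$ is small, and we remove it by a $C^1$-small correction supported in $\Omega$. We obtain $b\perp\cY$ whose critical set is $\bigcup_j\phi(C_j)$. Near this set $db(\xi)=0$, where $\xi=\phi_*\xi_0$.

Since the periods are non-zero, there is a smooth $\chi_0$ such that $(\alpha+d\chi_0)(\xi)$ is a non-zero constant on each $\phi(C_j)$. After a correction in $\Omega$ we have $\chi_0\perp\cY$. Put $\chi=\chi_0+Nb$. In a neighborhood of the circles that does not depend on $N$, the form $\alpha+d\chi$ does not vanish on $\xi$. Outside this neighborhood $|db|\ge c$. So $\alpha+d\chi$ has no zeros for large $N$.
\end{proof}

We now prove Theorem \ref{thmC}.

\emph{Step 1. A variational equation close to the given one.} Let $\Theta(y)=\sum_j\theta_jy^j$ be the polynomial of degree at most three with
\[\Theta(\bar\ka)=0,\qquad\Theta'(\bar\ka)=1,\qquad\Theta''(\bar\ka)=a_2/\bar\ka,\qquad\Theta'''=a_3/\bar\ka^2.\]
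Its degree is at most $n$, so we can define $P=\sum_j\theta_jH_j$. By \eqref{jet} and \eqref{Hj},
\[P-\Theta(F)=-\frac{\Theta''(H)-a_2\Theta'(H)/H}{2n(n-1)}\,q_2+\frac{\Theta'''-a_3\Theta'(H)/H^2}{3n(n-1)(n-2)}\,q_3+O(q_2^2).\]
Both numerators vanish at $H=\bar\ka$, and the derivative of the first one there is $\omega(F)/\bar\ka^2$. Hence
\begin{equation}\label{PF}
P=\Theta(F)+c_1(H-\bar\ka)q_2+O\big(\max_i|\ka_i-\bar\ka|^4\big),\qquad c_1=-\frac{\omega(F)}{2n(n-1)\bar\ka^2}\ne0.
\end{equation}
Let $\psi_1$ be as in Lemma \ref{notclosed}. With polynomials $\psi_2,\psi_3$ to be chosen, define $f_\e$ close to $\bar\ka$ by
\[\Theta(f_\e)=\psi^\e:=\e\psi_1+\e^2\psi_2+\e^3\psi_3.\]
For small $\e$ the function $f_\e$ is real analytic and admissible.

\emph{Step 2. Reduction of the variational equation.} The linearization of $P$ at $B_r(p)$ is the operator $L$ in \eqref{lin}. By the implicit function theorem in $C^{2,1/2}(S_p)$, for small $\e$ there are a unique $u_{p,\e}\in\ker\Pi$ close to $u_0$ and a vector $\xi_\e(p)\in p^\perp$ such that the corresponding body $K_{p,\e}$ satisfies
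\begin{equation}\label{red}
P(\ka)-\psi^\e(x)=\ip{\xi_\e(p)}{z}.
\end{equation}
The problem at $p=Oe_0$ is the problem at $e_0$ for $\psi^\e\circ O$. So these objects depend smoothly on $(p,\e)$. Put
\[E_\e(p)=\sum_j\frac{\theta_j}{\gamma_j}W_j(K_{p,\e})-\int_{K_{p,\e}}\psi^\e.\]
When $p$ moves with velocity $v$, the normal velocity of $\partial K_{p,\e}$ is $\ip vz+O(\e|v|)$. By \eqref{var} and \eqref{red},
\begin{equation}\label{dE}
dE_\e(p)v=\sin^nr\int_{S_p}\ip{\xi_\e(p)}z\ip vz\,dz+O(\e|\xi_\e(p)||v|).
\end{equation}

For $\e=0$ the balls $B_r(p)$ are critical points of the functional. So the first variation of $E_\e$ with respect to the prescribed function is $-M$, and we have the following expansion in $C^1(\bbS^{n+1})$:
\[E_\e=\text{const}-\e M\psi_1+\e^2(E^{(2)}-M\psi_2)+\e^3(E^{(3)}-M\psi_3)+O(\e^4).\]
Here $E^{(2)}$ depends only on $\psi_1$, and $E^{(3)}$ only on $\psi_1$ and $\psi_2$. We have $M\psi_1=0$. The map $\psi_1\mapsto E^{(2)}$ is quadratic and $O(n+2)$-equivariant. Therefore it takes values in the sum of those $\cH_j$ that occur in $\cH_3\otimes\cH_3$, namely $j=0,2,4,6$. By Lemma \ref{mult} we can choose $\psi_2$ with $M\psi_2=E^{(2)}$. Then
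\begin{equation}\label{third}
dE_\e=\e^3\,d(E^{(3)}-M\psi_3)+O(\e^4),\qquad\xi_\e=O(\e^3).
\end{equation}

Let $c_2=c_1n^2\sin^nr$ and $\alpha=dE^{(3)}-c_2\beta$. The form $d\alpha=-c_2\,d\beta$ is analytic and not identically zero, so it is non-zero on a dense set. We choose $\psi_3$ by Lemma \ref{nozero}. Then
\begin{equation}\label{choice}
\big|d(E^{(3)}-M\psi_3)-c_2\beta\big|\ge c>0\quad\text{on }\bbS^{n+1}.
\end{equation}

\emph{Step 3. Non-existence.} Suppose that $F=f_\e(x)$ has strictly convex solutions for a sequence $\e\to0$. Describe each by a function $u\in\ker\Pi$ about its centroid $p$. By Proposition \ref{compact}, $u-u_0\to0$ smoothly. Since $L$ is invertible on $\ker\Pi$ and $f_\e=\bar\ka+\e\psi_1+O(\e^2)$, the equation gives
\[u=u_0-\e c_r^{-1}w_p+O(\e^2)\quad\text{in }C^{2,1/2}.\]
By \eqref{lin},
\[H-\bar\ka=\e y_p+O(\e^2),\qquad q_2=n^2\e^2|\tf w_p|^2+O(\e^3).\]
Because $\Theta(F)=\psi^\e$ on the solution, \eqref{PF} becomes
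\[P(\ka)-\psi^\e(x)=c_1n^2\e^3y_p|\tf w_p|^2+O(\e^4)\quad\text{in }C^{0,1/2}.\]
We subtract \eqref{red} and obtain
\[(L+O(\e))(u-u_{p,\e})=c_1n^2\e^3y_p|\tf w_p|^2-\ip{\xi_\e(p)}z+O(\e^4),\]
where $O(\e)$ on the left is an operator from $C^{2,1/2}$ to $C^{0,1/2}$. By \eqref{third} the right-hand side is $O(\e^3)$, so $u-u_{p,\e}=O(\e^3)$. Now multiply by $\ip vz$ and integrate over $S_p$. The term containing $L$ drops out, and \eqref{dE} yields
\[dE_\e(p)=c_2\e^3\beta_p+O(\e^4).\]
For small $\e$ this contradicts \eqref{third} and \eqref{choice}.\qed

\begin{thebibliography}{99}

\bibitem{An} B. Andrews, \emph{Pinching estimates and motion of hypersurfaces by curvature functions}, J. Reine Angew. Math. \textbf{608} (2007), 17--33.

\bibitem{BIS} P. Bryan, M. N. Ivaki, J. Scheuer, \emph{Parabolic approaches to curvature equations}, arXiv:2003.14384.

\bibitem{dCW} M. P. do Carmo, F. W. Warner, \emph{Rigidity and convexity of hypersurfaces in spheres}, J. Differential Geom. \textbf{4} (1970), 133--144.

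\bibitem{GLZ} J. A. G\'alvez, Y. Lian, K. Zhang, \emph{The Minkowski problem in the three-sphere}, arXiv:2612.16597.

\bibitem{Ge} C. Gerhardt, \emph{Minkowski type problems for convex hypersurfaces in the sphere}, Pure Appl. Math. Q. \textbf{3} (2007), 417--449.

\bibitem{GD} A. Granas, J. Dugundji, \emph{Fixed point theory}, Springer, New York, 2003.

\bibitem{GG} B. Guan, P. Guan, \emph{Convex hypersurfaces of prescribed curvatures}, Ann. of Math. (2) \textbf{156} (2002), 655--673.

\bibitem{GM} P. Guan, X.-N. Ma, \emph{The Christoffel-Minkowski problem I: Convexity of solutions of a Hessian equation}, Invent. Math. \textbf{151} (2003), 553--577.

\bibitem{GLW} Q. Guang, Q.-R. Li, X.-J. Wang, \emph{The Minkowski problem in the sphere}, J. Differential Geom. \textbf{128} (2024), 723--771.

\bibitem{Kr} N. V. Krylov, \emph{Nonlinear elliptic and parabolic equations of the second order}, Reidel, Dordrecht, 1987.

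\bibitem{Le} C. Lech, \emph{A note on recurring series}, Ark. Mat. \textbf{2} (1953), 417--421.

\bibitem{Re} R. C. Reilly, \emph{Variational properties of functions of the mean curvatures for hypersurfaces in space forms}, J. Differential Geom. \textbf{8} (1973), 465--477.

\bibitem{RS} H. Rosenberg, G. Smith, \emph{Degree theory of immersed hypersurfaces}, Mem. Amer. Math. Soc. \textbf{265} (2020); arXiv:1010.1879.

\bibitem{Sc} M. Schneider, \emph{Closed magnetic geodesics on $S^2$}, J. Differential Geom. \textbf{87} (2011), 343--388.

\bibitem{So} G. Solanes, \emph{Integral geometry and the Gauss-Bonnet theorem in constant curvature spaces}, Trans. Amer. Math. Soc. \textbf{358} (2006), 1105--1115.

\bibitem{Ts} K. Tso, \emph{Deforming a hypersurface by its Gauss-Kronecker curvature}, Comm. Pure Appl. Math. \textbf{38} (1985), 867--882.

\bibitem{Ur} J. Urbas, \emph{An expansion of convex hypersurfaces}, J. Differential Geom. \textbf{33} (1991), 91--125.

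\bibitem{Wa} X.-J. Wang, \emph{Existence of convex hypersurfaces with prescribed Gauss-Kronecker curvature}, Trans. Amer. Math. Soc. \textbf{348} (1996), 4501--4524.

\bibitem{Ye} R. Ye, \emph{Foliation by constant mean curvature spheres}, Pacific J. Math. \textbf{147} (1991), 381--396.

\end{thebibliography}

\end{document}
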